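\documentclass[leqno, 11pt, a4paper]{amsart}

\usepackage{amsmath, amssymb, amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{conjecture}[definition]{Conjecture}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}

\numberwithin{equation}{section}

\begin{document}

\title{Smooth structures detected by the universal covering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $Z \# 2\CP \# 4\CPb$ has infinitely many smooth structures for every closed oriented $4$-manifold $Z$ of non positive curvature, in particular for every hyperbolic one. The same holds for $Z \# n(S^2\times S^2)$, where $n$ is an absolute constant. Nothing is assumed on the Betti numbers or on the gauge theoretic invariants of $Z$. The smooth structures are distinguished by an adjunction inequality on their universal coverings. The method applies to a much wider class of manifolds. For example it gives a homology $2\CP \# 4\CPb$ which has no non trivial finite covering and has infinitely many smooth structures.
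\end{abstract}

\maketitle

\section{Introduction}

Gauge theory sees little of a connected sum. The Donaldson and Seiberg-Witten invariants of $Z \# Y$ vanish as soon as $b^+(Z)$ and $b^+(Y)$ are both positive. It is natural to ask whether a large fundamental group can restore the lost information.

Kato, Sasahira and Wang \cite{KSW} approached the effect of the fundamental group on smooth structure by twisting the Donaldson invariant with the group $C^*$-algebra. They showed that exotic pairs remain exotic after connected sum with copies of $S^1\times S^3$. They pointed out that their argument stops at a summand with $b^+>0$ such as $T^2\times S^2$, and they conjectured that the twisted invariants obey the usual vanishing theorem.

In this paper we use the universal covering itself. We obtain exotic smooth structures on $Z\# Y$ with one fixed $Y$, for all $Z$ in the following class. Manifolds are smooth, connected and oriented unless we say otherwise.

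\begin{definition}
A closed $4$-manifold $Z$ is \emph{tame}, if every compact subset of its universal covering $\widetilde Z$ has a neighborhood which embeds, preserving orientation, in some closed $4$-manifold $N$ with $b^+(N)=0$.
\end{definition}

All manifolds of non positive sectional curvature are tame, and so are $T^2\times S^2$ and all mapping tori of closed $3$-manifolds. The class is closed under connected sums and blow-ups. See Section \ref{sec examples}.

\begin{theorem}\label{main}
There is an integer $n$ with the following property. Let $Y$ be one of
\[
 2\CP \# 4\CPb, \qquad K3 \# (S^2\times S^2), \qquad n(S^2\times S^2).
\]
Let $Z$ be a tame $4$-manifold such that $\pi_1(Z)$ has an element of infinite order. Then there are closed $4$-manifolds $X^1, X^2, \dots$, all homeomorphic to $Z\# Y$, such that:

$(1)$ No $X^i$ has a simply connected summand with $b^+>0$.

$(2)$ The universal coverings of $X^i$ and $X^j$ are not diffeomorphic for $i\neq j$.

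\noindent In particular $Z\# Y$ has infinitely many smooth structures.
\end{theorem}

\begin{corollary}\label{cor npc}
For every closed $4$-manifold $Z$ of non positive sectional curvature, both $Z\# 2\CP\#4\CPb$ and $Z\# n(S^2\times S^2)$ have infinitely many smooth structures.
\end{corollary}

The point is that $Y$ does not depend on $Z$. The volume and $b^+$ of a hyperbolic manifold $Z$ can be arbitrarily large, and we need no knowledge of its Seiberg-Witten invariants.

The same proof gives a single exotic family which survives all tame summands at once.

\begin{theorem}\label{survive}
There are closed symplectic $4$-manifolds $A^1, A^2,\dots$, all homeomorphic to $(S^1\times S^3)\#2\CP\#4\CPb$, such that $A^i\# Z$ is not diffeomorphic to $A^j\# Z'$ whenever $i\neq j$ and $Z, Z'$ are tame.
\end{theorem}

We also obtain small exotic manifolds for a large class of non commutative groups.

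\begin{corollary}\label{cor groups}
$(1)$ Let $\Gamma\neq 1$ be the fundamental group of a finite aspherical $2$-complex. Then some closed $4$-manifold with fundamental group $\Gamma$ and Euler characteristic $2\chi(\Gamma)+6$ has infinitely many smooth structures. No closed $4$-manifold with this group has Euler characteristic less than $2\chi(\Gamma)$.

$(2)$ There is a closed $4$-manifold with the integral cohomology ring of $2\CP\#4\CPb$, which has no non trivial finite covering and has infinitely many smooth structures.
\end{corollary}

In $(2)$ we have $b_1=0$ and $b^+$ is even. So the numerical Donaldson and Seiberg-Witten invariants vanish, and there is no finite covering on which to try again.

Let us recall what was known on exotic structures on $Z\# Y$. The case $b_1(Z)=b^+(Z)=0$ is due to Kotschick, Morgan and Taubes \cite{KMT}. Bauer's connected sum theorem \cite{Bauer} allows a few summands which have non trivial invariants of their own, such as products of surfaces of odd genus \cite{Sasa}. Nakamura \cite{Nakamura} treated any number of summands $S^2\times\Sigma_g$ and $S^1\times M^3$ by $Pin^-(2)$ monopoles, and this already covers $T^2\times S^2$. He uses a real line bundle on $Z$ with vanishing twisted $b^+$. This forces $\chi(Z)+\sigma(Z)\leq 0$, which fails for all hyperbolic manifolds. To our knowledge no $Y$ was known to work for all hyperbolic $Z$. The preprint \cite{Cond} derives exotic structures on hyperbolic manifolds themselves, conditionally on a recently proposed construction of exotic $4$-spheres. Nothing here depends on that proposal.

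The idea of using minimal genera in an infinite covering is not new. Gompf \cite{Gompf2} applied it to open manifolds, and Davis, Hayden, Huang, Ruberman and Sunukjian \cite{DHHRS} applied it to aspherical manifolds built by the reflection trick. Our smallest building block is a variant of a construction of Baldridge and Kirk \cite{BK2}.

Let us describe the idea of the proof. We take a symplectic manifold $A$ homeomorphic to $(S^1\times S^3)\#Y$, and glue it to $Z$ along a loop of infinite order. The result $X$ is homeomorphic to $Z\#Y$. A compact subset of $\widetilde X$ embeds in a connected sum of many symplectic manifolds, namely cyclic coverings of $A$, and the invariants of this sum vanish. However, when the degree of the coverings is large, each summand contains an essential torus far away from the compact subset. We join all the summands by symplectic sums along these tori. The connected sum spheres then stop separating, and they contribute only copies of $S^1\times S^3$. These are exactly the summands which do no harm.

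\subsection{A conjecture}
We do not know whether every closed aspherical $4$-manifold is tame, and so the following is left open.

\begin{conjecture}
$Z\#2\CP\#4\CPb$ has infinitely many smooth structures for every closed aspherical $4$-manifold $Z$.
\end{conjecture}

Our method does not reach $Y=S^4$ or $Y=S^2\times S^2$, since a symplectic manifold with fundamental group $\Z$ has positive even $b^+$. Nor does it decide whether a closed exotic pair can remain exotic after connected sum with $S^2\times S^2$. That manifold is not tame.

\vspace{2mm}

Section \ref{sec review} collects the gauge theory which we need. Section \ref{sec seeds} treats the group $\Z$, and Section \ref{sec general} treats general groups.

\section{Review of Seiberg-Witten gauge theory}\label{sec review}

\subsection{Basic classes}
Let $M$ be a closed $4$-manifold with $b^+(M)>1$. A \emph{basic class} is the first Chern class of a spin$^c$ structure with non zero Seiberg-Witten invariant. We use the following four facts.

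\vspace{1mm}

(S1) The canonical class of a symplectic form on $M$ is a basic class \cite{Taubes}.

(S2) Let $N$ be closed with $b_1(N)=b^+(N)=0$. There is a class $c_N\in H^2(N;\Z)$ such that $K+c_N$ is a basic class of $M\#N$ for every canonical class $K$ as in (S1) \cite{KMT}.

(S3) Let $c$ be a basic class and $\Sigma\subset M$ be a closed embedded surface of genus $g\geq1$ with $\Sigma\cdot\Sigma=0$. Then $|c\cdot\Sigma|\leq 2g-2$ \cite{KM, MST}.

(S4) If $M=M_1\#M_2$ with $b^+(M_1), b^+(M_2)>0$, then $M$ has no basic class \cite{Witten}.

\subsection{Symplectic constructions}
We write $\nu(F)$ for an open tubular neighborhood of $F$. Let $F_1\subset M_1$ and $F_2\subset M_2$ be symplectic surfaces of square zero with the same genus and the same area. Then the sum
\[
 M=(M_1\setminus\nu(F_1))\cup(M_2\setminus\nu(F_2))
\]
has a symplectic form, which agrees with the given forms away from the gluing region. This holds for any orientation preserving identification $F_1\cong F_2$ and any framings \cite{Gompf1}. Suppose that $D_i\subset M_i$ is a closed surface which meets $F_i$ transversely at one point, with the same sign $\epsilon$ for $i=1,2$. Then the canonical class evaluates on the glued surface as
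\begin{equation}\label{eq K}
 K_M\cdot(D_1\#D_2)=K_{M_1}\cdot D_1+K_{M_2}\cdot D_2+2\epsilon .
\end{equation}
See \cite[Section 2]{IP}.

Let $T$ be a Lagrangian torus with meridian $\mu$, and let $\ell$ be the Lagrangian push-off of an essential simple closed curve on $T$. \emph{Luttinger surgery on $T$ along $\ell$} reglues $\nu(T)$ so that $\ell\mu^{-1}$ bounds a disk. The result is symplectic, and the form is unchanged outside $\nu(T)$ \cite{ADK}. The Euler characteristic and the signature are also unchanged.

The next lemma is a version of \cite[Lemma 1.6]{Gompf1}.

\begin{lemma}\label{perturb}
Let $R_1,\dots,R_m$ be disjoint Lagrangian tori in a closed symplectic $4$-manifold $(M,\omega)$, which are linearly independent in $H_2(M;\R)$. Let $c_i\in\{0,1,-1\}$. Then there is a closed $2$-form $\eta$ such that $\omega+\varepsilon\eta$ is symplectic for small $\varepsilon>0$, and:

$(1)$ $R_i$ remains Lagrangian if $c_i=0$.

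$(2)$ $R_i$ is symplectic and $\int_{R_i}(\omega+\varepsilon\eta)=c_i\varepsilon$ if $c_i=\pm1$.
\end{lemma}

\begin{proof}
Take a closed form $\eta_0$ with $\int_{R_i}\eta_0=c_i$. Let $\eta_i$ be the pull-back to $\nu(R_i)$ of an area form on $R_i$ of total area $1$. Then $\eta_0-c_i\eta_i=d\alpha_i$ on $\nu(R_i)$. Put $\eta=\eta_0-\sum d(\rho_i\alpha_i)$, where $\rho_i$ is supported in $\nu(R_i)$ and is equal to $1$ near $R_i$.
\end{proof}

\subsection{Knot surgery along a Lagrangian torus}\label{sec knot}
For $k\geq1$ let $E_k$ be the exterior of the $(2,2k+1)$ torus knot, with meridian $m$ and longitude $l$. This knot is fibered of genus $k$. Put $P_k=S^1\times E_k$. For a Lagrangian torus $R\subset M$, the knot surgery of Fintushel and Stern \cite{FS} is
\[
 M(k)=(M\setminus\nu(R))\cup P_k .
\]
Here $l$ is glued to the meridian of $R$, and $S^1\times m$ to the Lagrangian push-off of $R$. We denote this push-off in $M(k)$ also by $R$.

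The standard degree one map from $E_k$ to the solid torus gives a map
\begin{equation}\label{eq collapse}
 P_k\to R\times D^2 ,
\end{equation}
which is the gluing map on the boundary and is an isomorphism on homology. So $M(k)$ and $M$ have the same intersection form.

The following lemma uses the reversal of the orientation of a Lagrangian torus, as in the work of McMullen-Taubes \cite{MT} and Vidussi \cite{Vidussi}.

\begin{lemma}\label{two classes}
Let $R$ be a Lagrangian torus in a closed symplectic $4$-manifold $(M,\omega)$. Suppose that a closed surface $D$ meets $R$ transversely at one point. Then $M(k)$ has two symplectic forms whose canonical classes satisfy
\[
 (K_+-K_-)\cdot x=4k\,(R\cdot x) \qquad\text{for all } x\in H_2(M(k);\Z).
\]
\end{lemma}

\begin{proof}
Orient $D$ so that $R\cdot D=1$. By Lemma \ref{perturb}, $R$ is symplectic for two forms $\omega_\pm=\omega\pm\varepsilon\eta$, with opposite orientations.

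Let $Q$ be the product of $S^1$ with the zero surgery on the knot. It fibers over $T^2$ with fiber $F$ of genus $k$. It has a symplectic form $\Omega$ for which $F$ and the section $S^1\times m$ are symplectic, the section having area $\varepsilon$. The manifold $M(k)$ is the sum of $(M,\omega_\pm)$ and $(Q,\pm\Omega)$ along $R$ and $S^1\times m$, for either sign. Let $K_\pm$ be the canonical classes. The canonical class of $\pm\Omega$ takes the value $\pm(2k-2)$ on $F$. So (\ref{eq K}) gives
\[
 K_\pm\cdot(D\#F)=K_M\cdot D\pm(2k-2)\pm2 .
\]
This is the formula for $x=D\#F$.

It remains to treat $x$ with $R\cdot x=0$. The group $H_2(P_k,\partial P_k;\Z)\cong\Z$ is detected by intersection with $R$, and so $x$ comes from $M\setminus\nu(R)$. On this part the two forms are joined by the symplectic forms $\omega+t\eta$, $|t|\leq\varepsilon$. Hence $K_+\cdot x=K_-\cdot x$.
\end{proof}

\begin{proposition}\label{closed bound}
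In the situation of Lemma \ref{two classes}, suppose $b^+(M)>1$. Let $N$ be a closed $4$-manifold with $b^+(N)=0$.

$(1)$ If $M(k)\#N=B\#B'$ and $B$ is simply connected, then $b^+(B)=0$ or $b^+(B')=0$.

$(2)$ If a closed embedded surface $\Sigma\subset M(k)\#N$ satisfies $\Sigma\cdot\Sigma=0$ and $R\cdot\Sigma\neq0$, then its genus is at least $k+1$.
\end{proposition}

\begin{proof}
Take disjoint loops in $N$ which form a basis of $H_1(N;\Q)$, and let $N_0$ be the result of surgery on them. Each surgery lowers $b_1$ by $1$, raises $\chi$ by $2$ and preserves $\sigma$. So $b_1(N_0)=b^+(N_0)=0$. By (S1) and (S2), both $K_\pm+c_{N_0}$ are basic classes of $M(k)\#N_0$.

$(1)$ Since $B$ is simply connected, the loops can be isotoped into the summand $B'$. Then $M(k)\#N_0=B\#B''$ with $b^+(B'')=b^+(B')$, and we apply (S4).

$(2)$ By general position the loops can be chosen disjoint from $\Sigma$. Then $\Sigma$ lies in $M(k)\#N_0$, and the numbers $\Sigma\cdot\Sigma$ and $R\cdot\Sigma$ are unchanged. If its genus $g$ is positive, then (S3) for the two basic classes gives
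\[
 4k\leq 4k\,|R\cdot\Sigma|=|(K_+-K_-)\cdot\Sigma|\leq 2(2g-2).
\]
So $g\geq k+1$. The case $g=0$ cannot occur, since adding a trivial handle would give a surface of genus $1<k+1$.
\end{proof}

\section{Building blocks for the commutative case}\label{sec seeds}

\subsection{Main statement}

\begin{definition}
Let $Y$ be a closed simply connected $4$-manifold. A \emph{seed} for $Y$ is a closed symplectic $4$-manifold $A$ with a Lagrangian torus $R$, such that:

$(1)$ $A$ is homeomorphic to $(S^1\times S^3)\#Y$, preserving orientation.

$(2)$ The map $\pi_1(\partial\nu(R))\to\pi_1(A\setminus\nu(R))$ is trivial.
\end{definition}

By $(2)$ we have $\pi_1(A\setminus\nu(R))\cong\pi_1(A)\cong\Z$. A null homotopy of the meridian gives an immersed sphere $D\subset A$, which meets $\nu(R)$ in exactly one normal disk. We call it the \emph{dual sphere}. Since $R\cdot R=0$ and $R\cdot D=\pm1$, the intersection form of $Y$ is indefinite.

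\begin{theorem}\label{seeds}
There are seeds for $2\CP\#4\CPb$, for $K3\#(S^2\times S^2)$, and for $n(S^2\times S^2)$ with some $n$.
\end{theorem}

Theorem \ref{seeds} follows from Propositions \ref{small seed} and \ref{spin seed} below.

We use two results on closed topological $4$-manifolds $A$ with $\pi_1(A)=\Z$. Put $\Lambda=\Z[t,t^{-1}]$. The module $H_2(\widetilde A;\Z)$ is free over $\Lambda$ of rank $b_2(A)$, and it has a non singular hermitian intersection form $\lambda$.

\vspace{1mm}

(T1) The form $\lambda$ and the Kirby-Siebenmann invariant determine $A$ up to orientation preserving homeomorphism \cite[Theorem 10.7A]{FQ}.

(T2) If $b_2(A)-|\sigma(A)|\geq6$, then $A$ is homeomorphic to the connected sum of $S^1\times S^3$ and a simply connected manifold \cite[Corollary 3]{HT}.

\subsection{Complements of Lagrangian tori}
We recall the computations of Baldridge and Kirk \cite[Theorem 2]{BK1}, \cite[Proposition 7]{BK2}. They are also stated in \cite{Torres}. Let $H$ be a torus with an open disk removed, with base point on its boundary.

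\vspace{2mm}

(B1) Let $s_1,t_1$ and $s_2,t_2$ be the standard generators of the two factors of $H\times H$. There are disjoint Lagrangian tori $T_1',T_2'\subset H\times H$, which are products of curves parallel to $s_1,s_2$ and to $t_1,s_2$ respectively. The fundamental group of their complement is generated by $s_1,t_1,s_2,t_2$.

(B2) Let $x,y$ and $a_1,b_1,a_2,b_2$ be the standard generators of the two factors of $H\times\Sigma_2$. There are disjoint Lagrangian tori $T_1,\dots,T_4\subset H\times\Sigma_2$. The fundamental group of their complement is generated by these six loops.

\vspace{2mm}

With one suitable path from the base point to each torus, the meridians and the Lagrangian push-offs are as follows.
\[
\begin{array}{c|c|c}
 \text{torus} & \text{meridian} & \text{push-offs} \\ \hline
 T_1' & [t_2^{-1},t_1^{-1}] & s_1,\ \ s_2 \\
 T_2' & [s_1^{-1},t_2] & t_1,\ \ t_2s_2t_2^{-1} \\ \hline
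 T_1 & [b_1^{-1},y^{-1}] & x,\ \ a_1 \\
 T_2 & [x^{-1},b_1] & y,\ \ b_1a_1b_1^{-1} \\
 T_3 & [b_2^{-1},y^{-1}] & x,\ \ a_2 \\
 T_4 & [x^{-1},b_2] & y,\ \ b_2a_2b_2^{-1}
\end{array}
\]
The three elements in each row lie on a $3$-torus, and so they commute.

\subsection{The small seed}

\begin{proposition}\label{small seed}
There is a seed for $2\CP\#4\CPb$.
\end{proposition}

\subsubsection{Construction}
Regard $H\times H$ as a subset of $T^2\times T^2$. The two coordinate tori through the base point are disjoint from $T_1'$ and $T_2'$. Resolve their intersection point, and blow up two points of the resulting surface. We get a symplectic surface $F_W$ of genus $2$ and square zero in $W=T^4\#2\CPb$.

Each exceptional sphere meets $F_W$ once. So removing $F_W$ does not change the fundamental group of $W\setminus(T_1'\cup T_2')$. This group is generated by the standard generators $s_1,t_1,s_2,t_2$ of $F_W$, and they satisfy
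\begin{equation}\label{eq W}
 [s_1,t_1]=[s_2,t_2]=[s_1,s_2]=1 .
\end{equation}
The first two relations come from the coordinate tori, and the third from the row of $T_1'$.

Form the symplectic sum $(H\times\Sigma_2)\cup(W\setminus\nu(F_W))$ of $T^2\times\Sigma_2$ and $W$. We identify the two surfaces by a diffeomorphism which induces
\[
 a_1\mapsto t_2^{-1},\qquad b_1\mapsto t_2s_2t_2^{-1},\qquad a_2\mapsto s_1,\qquad b_2\mapsto t_1 .
\]
It exists because this substitution takes $[a_1,b_1][a_2,b_2]$ to $[s_2,t_2][s_1,t_1]$. Then perform five Luttinger surgeries:
\[
 T_1 \text{ along } a_1,\quad T_3 \text{ along } a_2,\quad T_4 \text{ along } y,\quad T_1' \text{ along } s_2,\quad T_2' \text{ along } t_1 .
\]
Let $A$ be the result and put $R=T_2$. Then $A$ is symplectic with $\chi(A)=6$ and $\sigma(A)=-2$. Let $F=\{pt\}\times\Sigma_2$ be a surface in the gluing hypersurface $\partial H\times\Sigma_2$, away from the base point.

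\subsubsection{The fundamental group}
Put $G=\pi_1(A\setminus(F\cup R))$. In the complement of $F$, the two sides are glued along the product of an interval with $\Sigma_2$. So $G$ is generated by $x,y,a_1,b_1,a_2,b_2$. By (\ref{eq W}) the identifications read
\[
 a_1=t_2^{-1},\qquad b_1=s_2,\qquad a_2=s_1,\qquad b_2=t_1 .
\]

Again by (\ref{eq W}), $a_2$ commutes with $b_1$ and $b_2$. The row of $T_4$ then shows that $a_2$ commutes with $y$. The surgery on $T_1$ gives $a_1=[b_1^{-1},y^{-1}]$, and so $a_2$ commutes with $a_1$. This means that the meridian of $T_2'$ is trivial. Hence the surgery on $T_2'$ gives $b_2=t_1=1$.

Now the meridians of $T_1',T_3,T_4$ are trivial, and the surgeries on these tori give $b_1=a_2=y=1$. It follows that $a_1=1$. Thus $G$ is generated by $x$.

The class in $H^1(H\times\Sigma_2;\Z)$ dual to $x$ vanishes on the boundary, so it extends by zero over the other side. It also vanishes on the five curves which bound disks after the surgeries. So it extends to $A$, and
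\[
 G=\pi_1(A)=\Z .
\]
All three elements in the row of $R=T_2$ are trivial in $G$, which is condition $(2)$ of a seed. Moreover $\pi_1(F)$ maps trivially to $\pi_1(A)$. The meridian of $F$ is the product of $[x,y]^{\pm1}$ and a meridian of $F_W$, and so it is trivial in $G$.

\subsubsection{The homeomorphism type}
We have $b^+(A)=2$ and $b^-(A)=4$. The disjoint surfaces $F$ and $R$ lift to $\widetilde A$. They give classes $u_1,u_2\in H_2(\widetilde A;\Z)$ with $\lambda(u_i,u_j)=0$. Since their meridians are trivial in $G$, there are spherical classes $v_1,v_2$ with $\lambda(u_i,v_j)=\delta_{ij}$.

Take a parallel copy of a coordinate torus in $W$, and an exceptional sphere with reversed orientation. They meet $F_W$ once each, with opposite signs. Tubing along $F_W$ gives an embedded surface of square $-1$ in $W\setminus(F_W\cup T_1'\cup T_2')$. All of $s_1,t_1,s_2,t_2$ are trivial in $\pi_1(A)$, so this surface lifts to $\widetilde A$. Its class $e$ satisfies $\lambda(e,e)=-1$ and $\lambda(e,u_i)=0$.

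Add multiples of $e$ to $v_1,v_2$ so that $\lambda(e,v_i)=0$. Next add a multiple of $u_1$ to $v_2$ so that $\lambda(v_1,v_2)=0$. Adding $pu_i$ to $v_i$ changes $\lambda(v_i,v_i)$ by $p+\bar p$ and preserves the other conditions. So we can also arrange $\lambda(v_i,v_i)\in\{0,1\}$.

The five classes $e,u_1,v_1,u_2,v_2$ now have an integral unimodular intersection matrix. Their orthogonal complement is a stably free $\Lambda$-module of rank $1$, and hence is free. The square of its generator is a self-conjugate unit of $\Lambda$, which is $\pm1$. Thus $\lambda$ is extended from an odd integral form with $b^+=2$ and $b^-=4$. Such a form is diagonalizable. By (T1), $A$ is homeomorphic to $(S^1\times S^3)\#2\CP\#4\CPb$. This proves Proposition \ref{small seed}.

\subsection{Spin seeds}

\begin{proposition}\label{spin seed}
Let $B$ be a closed simply connected symplectic $4$-manifold with $b^\pm(B)\geq2$. Suppose that it contains a symplectic torus $T$ of square zero with simply connected complement. Then there is a seed for $B\#(S^2\times S^2)$.
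\end{proposition}

This applies to an elliptic $K3$ surface with a regular fiber. There are also such pairs $(B,T)$ with $B$ spin of signature zero. They are the manifolds on which knot surgery produces infinitely many smooth structures on sums of $S^2\times S^2$; see \cite{Park, BH}. Such a $B$ is homeomorphic to $(n-1)(S^2\times S^2)$ for some $n$, and this is the constant $n$ in our theorems.

\begin{proof}
Form the symplectic sum $(B\setminus\nu(T))\cup(T^2\times H)$ of $B$ and $T^4$. It contains the tori $T_1',T_2'$. Let $A$ be the result of Luttinger surgery on $T_1'$ along $s_2$, and put $R=T_2'$.

The loops $s_1,t_1$ lie on $T^2\times\partial H$, and so they are trivial in $\pi_1(A\setminus R)$. Hence both meridians in the table are trivial, and the surgery gives $s_2=1$. So $\pi_1(A\setminus R)$ is generated by $t_2$, and the row of $R$ is trivial. The class dual to $t_2$ extends to $A$ as before. Therefore $\pi_1(A)=\Z$. Since $\chi(A)=\chi(B)$, we have $b_2(A)=b_2(B)+2$.

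Represent a basis of $H_2(B;\Z)$ by surfaces which meet $\nu(T)$ in distinct normal disks. Replace each disk by a surface $\{pt\}\times H$, where $pt$ is near the base point. This preserves all intersection numbers. The torus $R$ and a product torus parallel to $s_1\times t_2$ are disjoint from these surfaces and from $T_1'$, and they span a hyperbolic plane. We have found a unimodular sublattice of full rank. So $A$ has the intersection form of $B\#(S^2\times S^2)$. Now (T2) and Freedman's classification give the homeomorphism type.
\end{proof}

\subsection{Knot surgery on a seed}
Let $(A,R)$ be a seed for $Y$, with dual sphere $D$. Choose an embedded loop $\delta$ which generates $\pi_1(A)$. Take a tubular neighborhood $S^1\times B^3$ of $\delta$, disjoint from $D$ and from the closure of $\nu(R)$. Put
\[
 A_k=A(k),\qquad A_k^\circ=A_k\setminus\nu(\delta).
\]

\begin{lemma}\label{homeo}
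$A_k$ is homeomorphic to $A$, and $A_k^\circ$ is homeomorphic to $(S^1\times B^3)\#Y$, preserving orientation. The map $\pi_1(P_k)\to\pi_1(A_k)$ is trivial.
\end{lemma}

\begin{proof}
The group $\pi_1(P_k)$ is normally generated by loops on its boundary. These are trivial in $A\setminus\nu(R)$. So $\pi_1(A_k)=\Z$ and $\pi_1(P_k)$ maps trivially.

The map (\ref{eq collapse}) extends by the identity to a degree one map $A_k\to A$, which is an isomorphism on $\pi_1$. Both $P_k$ and $R\times D^2$ lift to the universal coverings. By the Mayer-Vietoris sequence, the induced map $H_2(\widetilde A_k;\Z)\to H_2(\widetilde A;\Z)$ is an isomorphism. It preserves $\lambda$ because the degree is one. So (T1) gives the first claim.

A homeomorphism $A_k\to(S^1\times S^3)\#Y$ takes $\delta$ to a locally flat circle homotopic to $S^1\times\{pt\}$, up to orientation. In a topological $4$-manifold, homotopic locally flat circles are ambient isotopic, and normal bundles are unique \cite[Chapters 8 and 9]{FQ}. This gives the second claim.
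\end{proof}

\section{Smooth structures for the non commutative case}\label{sec general}

Throughout this section we fix a seed $(A,R)$ for $Y$.

\subsection{Construction of $X_k$}
Let $Z$ be tame, and let $\gamma\subset Z$ be an embedded loop of infinite order in $\Gamma=\pi_1(Z)$. Put $Z^\circ=Z\setminus\nu(\gamma)$ and
\[
 X_k=X_k(Z,\gamma)=Z^\circ\cup_{S^1\times S^2}A_k^\circ .
\]
The gluing map is the identity on $S^1$ and a reflection on $S^2$.

Every homeomorphism of $S^1\times S^2$ extends over $S^1\times B^3$. So by Lemma \ref{homeo}, the manifold $X_k$ is homeomorphic to $Z\#Y$, and the summand $Y$ lies in $A_k^\circ$.

The map $\pi_1(S^1\times S^2)\to\pi_1(A_k^\circ)$ is an isomorphism, and $\gamma$ has infinite order. Hence $\pi_1(X_k)=\Gamma$ and
\begin{equation}\label{eq cover}
 \widetilde X_k=\widetilde{Z^\circ}\ \cup\bigcup_{j\in\Gamma/\langle\gamma\rangle}(\widetilde{A_k^\circ})_j .
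\end{equation}
Here $\widetilde{Z^\circ}$ is obtained from $\widetilde Z$ by removing a locally finite family of tubes $(\R\times B^3)_j$. Similarly $\widetilde{A_k^\circ}$ is obtained from $\widetilde A_k$ by removing one tube $\R\times B^3$. The pieces are glued along the boundaries $(\R\times S^2)_j$.

Fix a lift $\widetilde P\subset\widetilde X_k$ of $P_k$, and let $\widetilde R\subset\partial\widetilde P$ be the lift of $R$.

\subsection{Compact subsets of the universal covering}
The next proposition is the main step.

\begin{proposition}\label{transplant}
Let $C\subset\widetilde X_k$ be a compact subset which contains $\widetilde P$. Then there exist:
\begin{itemize}
\item a closed symplectic $4$-manifold $M$ with $b^+(M)>1$,
\item a Lagrangian torus $R_*\subset M$, which some closed surface meets transversely at one point, and
\item a closed $4$-manifold $N'$ with $b^+(N')=0$,
\end{itemize}
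such that a neighborhood of $C$ embeds in $M(k)\#N'$, preserving orientation. Here $M(k)$ is the knot surgery along $R_*$. The embedding takes $\widetilde R$ to $R_*$, and its image is disjoint from a closed surface of positive square.
\end{proposition}

\begin{proof}
\emph{Step 1: a connected sum.}
The set $C$ meets only finitely many of the pieces $(\widetilde{A_k^\circ})_j$ in (\ref{eq cover}). Number them as $j=1,\dots,r$, so that $\widetilde P$ lies in the first one. Choose $L$ so large that
\[
 C\cap(\R\times S^2)_j\subset(-L,L)\times S^2 \qquad (j=1,\dots,r).
\]
The sets $[-L,L]\times B^3$ are $4$-balls in the tubes of $\widetilde Z$ and of $\widetilde A_k$. Use these balls to form the connected sum of $\widetilde Z$ with $r$ copies of $\widetilde A_k$, with the same gluing along $(-L,L)\times S^2$ as in (\ref{eq cover}). Then a neighborhood of $C$ in $\widetilde X_k$ is also an open subset of this connected sum.

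\vspace{1mm}

\emph{Step 2: closing up the summands.}
Consider the union of $C\cap\widetilde{Z^\circ}$ and the $r$ balls in $\widetilde Z$. It is compact. Since $Z$ is tame, a neighborhood of it embeds in a closed manifold $N$ with $b^+(N)=0$.

In the $j$-th copy of $\widetilde A_k$, let $C_j$ be the union of the ball and $C\cap(\widetilde{A_k^\circ})_j$. For large $m$, a neighborhood of $C_j$ projects injectively to the $m$-fold cyclic covering of $A_k$. This covering contains $m$ lifts of $P_k$. The number of those which meet the image of $C_j$ is bounded independently of $m$. So we can fix $m$ such that, for each $j$, the image misses at least one lift.

Let $\hat A_j$ be a copy of the $m$-fold cyclic covering of $A$, with the pulled back symplectic form. The torus $R$ has $m$ lifts $R_{j,0},\dots,R_{j,m-1}$ in $\hat A_j$. The $m$-fold covering of $A_k$ is the knot surgery of $\hat A_j$ along all of them. Number the lifts so that the image of $C_j$ misses the copy of $P_k$ at $R_{j,0}$. Then we can undo the knot surgery at this torus without touching $C_j$.

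Let $V_j$ be the knot surgery of $\hat A_j$ along $R_{j,1},\dots,R_{j,m-1}$. We have embedded a neighborhood of $C$ in
\begin{equation}\label{eq sum}
 N\#V_1\#\cdots\#V_r ,
\end{equation}
away from all $\nu(R_{j,0})$. The piece $\widetilde P$ goes to the copy of $P_k$ at one of the tori $R_{1,i}$ with $i\geq1$. Call this torus $R_*$.

\vspace{1mm}

\emph{Step 3: joining the summands.}
The dual sphere $D$ has $m$ lifts to $\hat A_j$. The $i$-th one meets $\nu(R_{j,i})$ in one normal disk, and misses the other $\nu(R_{j,i'})$. So the tori $R_{j,i}$ are linearly independent in $H_2(\hat A_j;\R)$. By Lemma \ref{perturb} we can perturb the symplectic forms so that $R_*$ remains Lagrangian, while all the other $R_{j,i}$ become symplectic with the same area $\varepsilon$.

Perform knot surgery along all $R_{j,i}\neq R_*$ with $i\geq1$. These are symplectic sums, as in the proof of Lemma \ref{two classes}. Next take an elliptic $K3$ surface whose fibers have area $\varepsilon$. Choose $r$ fibers $f_1,\dots,f_r$ inside a tubular neighborhood of one regular fiber $f$. Form the symplectic sum which identifies $f_j$ with $R_{j,0}$ for every $j$. Let $M$ be the resulting connected symplectic manifold.

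The torus $R_*$ is Lagrangian in $M$. Its dual sphere is untouched by these operations, and resolving the double points gives an embedded surface which meets $R_*$ once. The orthogonal complement of $[f]$ in $H_2(K3;\Z)$ is carried by $K3\setminus\nu(f)$, and it contains a positive definite sublattice of rank $2$. So $b^+(M)>1$.

By construction, $M(k)$ is the sum of $V_1,\dots,V_r$ with $K3$ along the tori $R_{j,0}$. Perform the same sums on the manifold (\ref{eq sum}). They take place away from the image of $C$. The result is obtained by removing $r$ balls from each of $M(k)$ and $N$, and identifying the boundary spheres in pairs. Both manifolds are connected, so the result is
\[
 M(k)\#N',\qquad N'=N\#(r-1)(S^1\times S^3).
\]
The $r$ balls in $M(k)$ can be joined by arcs which miss the copy of $P_k$ at $R_*$. So this copy lies in the summand $M(k)$. Finally $b^+(N')=0$, and the image of $C$ is disjoint from $K3\setminus\nu(f)$.
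\end{proof}

\subsection{A genus invariant}
Let $U$ be a $4$-manifold, not necessarily compact. We call $x\in H_2(U;\Q)$ \emph{visible}, if $x\cdot x'\neq0$ for some $x'\in H_2(U;\Q)$.

\begin{definition}
Let $g(U)\in\Z_{\geq0}\cup\{\infty\}$ be the least $g$ with the following property. For every visible class $x$ with $x\cdot x=0$, there is a closed embedded surface $\Sigma\subset U$ of genus at most $g$ with $\Sigma\cdot\Sigma=0$ and $x\cdot\Sigma\neq0$.
\end{definition}

This is a diffeomorphism invariant of $U$, and it does not depend on the orientation.

\begin{proposition}\label{genus}
There are integers $g_k$, which depend only on the seed and on $k$, such that
\[
 k+1\ \leq\ g(\widetilde X_k)\ \leq\ g_k
\]
for all tame $Z$ and all $\gamma$ of infinite order.
\end{proposition}

\begin{proof}
Let us verify the lower bound. The class $[\widetilde R]$ has square zero. Lift the dual sphere $D$, and replace its normal disk by a Seifert surface in $\widetilde P$. This gives a cycle in $\widetilde X_k$ which meets $\widetilde R$ once, and so $[\widetilde R]$ is visible.

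Let $\Sigma\subset\widetilde X_k$ be a closed embedded surface with $\Sigma\cdot\Sigma=0$ and $\widetilde R\cdot\Sigma\neq0$. Apply Proposition \ref{transplant} to $C=\Sigma\cup\widetilde P$. We obtain a copy of $\Sigma$ in $M(k)\#N'$ with $\Sigma\cdot\Sigma=0$ and $R_*\cdot\Sigma\neq0$. Its genus is at least $k+1$ by Proposition \ref{closed bound} $(2)$.

Next we verify the upper bound. The form on $H_2(Y;\Q)$ is non degenerate and has a non zero isotropic vector. So $H_2(Y;\Q)$ is spanned by finitely many integral classes $y_1,\dots,y_p$ of square zero. By Lemma \ref{homeo} we can regard them as classes in $H_2(\widetilde{A_k^\circ};\Z)$, carried by one lift of the topological summand $Y$. Represent each $y_i$ by a smooth closed embedded surface in the interior of $\widetilde{A_k^\circ}$. Let $g_k$ be the largest of their genera.

The homeomorphism $X_k\cong Z\#Y$ gives an orthogonal decomposition
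\[
 H_2(\widetilde X_k;\Q)=H_2(\widetilde Z;\Q)\oplus\bigoplus_{\Gamma}H_2(Y;\Q).
\]
The second summand is non degenerate. It is spanned by the translates of our surfaces under the deck transformations, and these have square zero and genus at most $g_k$.

Suppose that $x\cdot x=0$ and that $x$ is orthogonal to all these translates. Then $x\in H_2(\widetilde Z;\Q)$. The form on this summand is negative semi-definite because $Z$ is tame. An isotropic vector of a semi-definite form is orthogonal to every vector. So $x$ is not visible, and hence $g(\widetilde X_k)\leq g_k$.
\end{proof}

\subsection{Proofs of the theorems}
Put $k_1=1$ and $k_{i+1}=g_{k_i}$. Then the intervals $[k_i+1,\,g_{k_i}]$ are mutually disjoint.

\begin{proof}[Proof of Theorem \ref{main}]
Take a seed for $Y$ from Theorem \ref{seeds}, and put $X^i=X_{k_i}(Z,\gamma)$. These manifolds are homeomorphic to $Z\#Y$. By Proposition \ref{genus}, the invariant $g$ takes different values on their universal coverings. This gives $(2)$.

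Suppose that $X^i$ has a simply connected summand $B$ with $b^+(B)>0$. The complement $B_0$ of an open ball in $B$ lifts to the universal covering. Apply Proposition \ref{transplant} to $C=B_0\cup\widetilde P$. We obtain a decomposition $M(k_i)\#N'=B\#B'$, where $B'$ contains a surface of positive square. This contradicts Proposition \ref{closed bound} $(1)$, and so $(1)$ holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{survive}]
Take the seed of Proposition \ref{small seed} and put $A^i=A_{k_i}$. It is symplectic by Lemma \ref{two classes}, and Lemma \ref{homeo} gives its homeomorphism type. If $Z$ is tame, then so is $(S^1\times S^3)\#Z$ by Lemma \ref{tame} below. For $\gamma=S^1\times\{pt\}$ we have
\[
 X_k((S^1\times S^3)\#Z,\gamma)=A_k\#Z .
\]
So the invariant $g$ of the universal covering of $A^i\#Z$ lies in $[k_i+1,\,g_{k_i}]$ for every tame $Z$. It therefore determines $i$.
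\end{proof}

\subsection{Examples}\label{sec examples}

\begin{lemma}\label{tame}
The following closed $4$-manifolds are tame.

$(1)$ Those whose universal covering is diffeomorphic to $\R^4$, $S^2\times\R^2$ or $S^3\times\R$, and also $\CPb$.

$(2)$ Connected sums of tame manifolds.

$(3)$ Mapping tori of closed $3$-manifolds.

$(4)$ The boundary of a compact aspherical $5$-dimensional handlebody $V$ with handles of index at most $2$.
\end{lemma}

\begin{proof}
$(1)$ The three open manifolds embed in $S^4$, and $b^+(\CPb)=0$.

$(2)$ The universal covering of $Z_1\#Z_2$ is a connected sum, along a tree, of copies of $\widetilde Z_1$ and $\widetilde Z_2$. A compact subset lies over a finite subtree. In each copy over this subtree, take the union of the part of the subset with the finitely many balls involved. Embed a neighborhood of it in a closed manifold with $b^+=0$, and form the connected sum of these manifolds along the subtree.

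$(3)$ By geometrization, the universal covering of a closed prime $3$-manifold is $S^3$, $S^2\times\R$ or $\R^3$. Arguing as in $(2)$, compact subsets of the universal covering of any closed $3$-manifold embed in $S^3$. So those of the universal covering of a mapping torus embed in $S^3\times\R\subset S^4$.

$(4)$ We have $\pi_1(\partial V)=\pi_1(V)$, and so the universal covering of $\partial V$ is $\partial\widetilde V$. A compact subset of $\partial\widetilde V$ has a neighborhood in $\partial V'$ for some finite connected subhandlebody $V'\subset\widetilde V$. There are no $3$-handles, so $H_2(V';\Q)$ injects into $H_2(\widetilde V;\Q)=0$. Then also $H_3(V',\partial V';\Q)\cong H^2(V';\Q)=0$. Hence $b_2(\partial V')=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor npc}]
By the Cartan-Hadamard theorem, $\widetilde Z$ is diffeomorphic to $\R^4$. The group $\pi_1(Z)$ is non trivial and torsion free. So Theorem \ref{main} applies.
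\end{proof}

\begin{proof}[Proof of Corollary \ref{cor groups}]
$(1)$ Thicken the $2$-complex to an oriented $5$-dimensional handlebody $V$, and put $Z=\partial V$. Then $Z$ is tame, $\pi_1(Z)=\Gamma$ is torsion free, and $\chi(Z)=2\chi(\Gamma)$. Theorem \ref{main} applies to $Z\#2\CP\#4\CPb$, whose Euler characteristic is $2\chi(\Gamma)+6$.

For any closed $4$-manifold $X$ with $\pi_1(X)=\Gamma$, the space $H^2(\Gamma;\Q)$ injects into $H^2(X;\Q)$. Its image is isotropic because $H^4(\Gamma;\Q)=0$. So $b_2(X)\geq2b_2(\Gamma)$, and hence $\chi(X)\geq2\chi(\Gamma)$.

$(2)$ Apply the construction in $(1)$ to Higman's group
\[
 \Gamma=\langle\, h_i\ (i\in\Z/4)\ \mid\ h_ih_{i+1}h_i^{-1}=h_{i+1}^2 \,\rangle .
\]
It is infinite and has no proper subgroup of finite index \cite{Higman}. Its presentation complex is aspherical and acyclic \cite{DV}. So $Z=\partial V$ is an integral homology sphere, and $Z\#2\CP\#4\CPb$ has the required properties.
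\end{proof}

\end{document}
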